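\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\nrd}{nrd}
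\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Anticyclotomic twists at non-ordinary primes]{Non-vanishing of anticyclotomic twists of elliptic curves\\ at non-ordinary primes of higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a modular elliptic curve without complex multiplication over a totally real field $F$, let $K/F$ be a CM extension and let $\p$ be a prime of $F$ of local degree $d$. Cornut and Vatsal showed that each deep layer of the anticyclotomic $\Z_p^d$-extension of $K$ has at least one character $\chi$ for which $L(E/K,\chi,s)$ has the least central order of vanishing allowed by its sign. Under two hypotheses, neither of which concerns $\p$, we prove that such characters have density one. The reduction of $E$ at $\p$ may be supersingular or additive, and $\p$ need not split in $K$. As an application, we determine the main term in the growth of the Mordell--Weil rank of $E$ along the tower.
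\end{abstract}

\maketitle

\section{Introduction}

A guiding expectation in Iwasawa theory is that, in a tower of self-dual twists of an elliptic curve, nearly every $L$-function vanishes at the center to order $0$ or $1$, according to its sign. For the anticyclotomic $\Z_p$-extension of an imaginary quadratic field this was conjectured by Mazur (\cite{Maz}) and proved by Vatsal and Cornut (\cite{Vat1}, \cite{Vat2}, \cite{Cor}).

In \cite{CV1} and \cite{CV2}, Cornut and Vatsal studied the same question for a CM extension $K$ of a totally real field $F$; see also \cite{AN}. A prime $\p\mid p$ of $F$ now gives an anticyclotomic extension with group $\Gamma\simeq\Z_p^d$, where $d=[F_\p:\Q_p]$. Their theorem provides \emph{one} character with minimal order of vanishing at each sufficiently deep level. If $d=1$, Galois conjugation then accounts for all the characters of that level. If $d>1$, it accounts for about $p^n$ of the $p^{nd}$ characters of $\Gamma/p^n\Gamma$.

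How much more can be deduced depends on the reduction of the curve at $\p$. In the ordinary case, special values and Heegner points are interpolated over $\Z_p[\![\Gamma]\!]$ (see, e.g., \cite{How}, \cite{VO}). A nonzero element of this ring vanishes only on a thin set of characters (\cite{Mon}), so the theorem of Cornut--Vatsal spreads to almost all of them.

This reasoning is not available at non-ordinary primes. If $a_\p(E)=0$, for example, the interpolating function has logarithmic growth of order $d/2$. When $d\ge2$ this leaves room for functions such as $\log(1+T_1)/T_1$, which is nonzero at characters of every level and yet vanishes on a set of density one. To our knowledge, it was not known that even a positive proportion of the twists have minimal order of vanishing at a general non-ordinary prime with $d>1$.

Here we prove that the proportion tends to $1$, for both signs and with no condition at $\p$.

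\subsection{Setup and notation}

Let $F$ be a totally real field of degree $g\ge2$. Let $E/F$ be a modular elliptic curve without complex multiplication over $\bar\Q$, and let $\pi$ be the associated automorphic representation of $\GL_2$ over $F$. Fix a totally imaginary quadratic extension $K/F$, a prime number $p$ (possibly $2$) and a prime $\p\mid p$ of $F$. Put $d:=[F_\p:\Q_p]$.

The union of the ring class fields of $K$ of $\p$-power conductor contains a unique $\Z_p^d$-extension $K_\infty/K$. We write $\Gamma:=\Gal(K_\infty/K)$ additively, set $\Gamma_n:=\Gamma/p^n\Gamma$, and let $K_n$ be the subfield with group $\Gamma_n$. Finite order characters take values in $\bar\Q$, which we embed in $\mathbb C$ and in $C:=\mathbb C_p$. The symbol $|\cdot|$ denotes the absolute value of $C$. We write $\hat F$ and $\hat K$ for the finite ad\`eles, and a superscript $\p$ removes the component at $\p$.

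Let $\Sigma_K$ consist of the archimedean places of $F$ and the primes $\fl\ne\p$ of multiplicative reduction for $E$ such that $K_\fl$ is a field over which the reduction is split. Define $j\in\{0,1\}$ by
\[ j\equiv\#\Sigma_K\pmod 2. \]

\subsection{Important hypotheses}

We give names to our two assumptions and indicate where they are needed.

\begin{itemize}
\item[\textbf{(Add)}] Every prime $\fl\ne\p$ of additive reduction for $E$ splits in $K$.
\begin{itemize}
\item This is used in \S\ref{sec:periods}. It holds for every $K$ if $E$ is semistable away from $\p$. It implies that $L(E/K,\chi,s)$ has sign $(-1)^j$ for all but finitely many finite order characters $\chi$ of $\Gamma$.
\end{itemize}
\item[\textbf{(Inert)}] Some prime number is inert in $F$.
\begin{itemize}
\item This is used only in \S\ref{sec:transfer}. It holds if $F/\Q$ is cyclic, if $g$ is prime, or if the Galois closure of $F$ has group $S_g$. It also holds if $p$ itself is inert in $F$, in which case $K_\infty$ is the full anticyclotomic $\Z_p^g$-extension of $K$.
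\end{itemize}
\end{itemize}

Both hypotheses are assumed from Section \ref{sec:shimura} on. No condition is placed on the Galois module $E[p]$.

\subsection{Main results}

The following is proved as Theorem \ref{thm:main}.

\begin{theorem}\label{thm:A}
If \textbf{(Add)} and \textbf{(Inert)} hold, then
\[ \#\bigl\{\chi:\Gamma_n\to\bar\Q^\times\;\big|\;\ord_{s=1}L(E/K,\chi,s)\ne j\bigr\}=o(p^{nd})\qquad(n\to\infty). \]
\end{theorem}

In Section \ref{sec:rank} we derive an asymptotic formula for Mordell--Weil ranks.

\begin{theorem}\label{thm:B}
If \textbf{(Add)} and \textbf{(Inert)} hold, then
\[ \lim_{n\to\infty}\frac{\rank E(K_n)}{[K_n:K]}=j. \]
\end{theorem}

\begin{remark}
At a supersingular prime, the trace of a CM point over $\Gamma_n[p^k]$ is divisible by a power of $p$ that grows with $k$. The main point of this paper is that the trace over a subgroup of $\Gamma_n[p^k]$ of \emph{corank one} has bounded divisibility (Proposition \ref{prop:indiv}). A $p$-adic Jensen inequality then bounds the density of vanishing by $O(1/k)$ for every $k$.

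Equidistribution turns the assertion about traces into a lower bound for the $p$-adic norm of a quaternionic form in terms of its Whittaker function at $\p$ (Theorem \ref{thm:W}). We prove this bound at a cusp of the Hilbert modular variety, using the Hodge--Tate map. We carry it to Shimura sets and curves by the cycles of Tian--Xiao (\cite{TX}) and by dual graphs, as in Ribet's work \cite{Rib}. For $\GL_2(\Q_p)$, related links between $p$-adic completions, Kirillov models and coherent cohomology appear in \cite{Col} and \cite{Pan}.
\end{remark}

\subsection{Future directions}

Our error terms are ineffective, because \cite{CV1} relies on Ratner's theorems. We do not show that the exceptional characters are finite in number, and Theorem \ref{thm:A} says nothing about a given $\Z_p$-subextension of $K_\infty$ when $d>1$.

One would also like to remove \textbf{(Inert)}. Its role is to ensure that the cycles we use are detected by the Hodge--Tate map. An integral form of the plectic Galois action studied in \cite{JP} might do this for every $F$.

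\section{Shimura curves and toric periods}\label{sec:shimura}

\subsection{Shimura sets and curves}

We follow \cite[\S\S3.1--3.2]{YZZ}. Call a finite set $\Sigma$ of places of $F$ \emph{admissible} if it consists of all the archimedean places and some primes $\fl\neq\p$ of multiplicative reduction. Let $\mathbb B_\Sigma$ be the quaternion algebra over the ad\`eles of $F$ ramified exactly at $\Sigma$, and let
\[ G_\Sigma=\GL_2(F_\p)\times G_\Sigma^\p \]
be the unit group of its finite part. A \emph{level} is a compact open subgroup $U=U_\p U^\p$. We always take $U^\p$ so small that $\GL_2(\cO_{F_\p})U^\p$ is neat. Then $U$ is neat for every $U_\p$.

If $\#\Sigma$ is even, $\mathbb B_\Sigma$ comes from a definite algebra $B/F$, and we put $X_\Sigma(U):=B^\times\backslash G_\Sigma/U$. If $\#\Sigma$ is odd, $X_\Sigma(U)$ is the projective Shimura curve over $F$ attached to $\mathbb B_\Sigma$. Its base change along any real place $\tau$ is the complex Shimura curve of the algebra ramified at $\Sigma\smallsetminus\{\tau\}$.

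The finite part of the Jacquet--Langlands transfer of $\pi$ has an absolutely irreducible $\Q$-model $\pi_\Sigma=\pi_\p\otimes\pi_\Sigma^\p$. In the even case it is spanned by functions $X_\Sigma(U)\to\Z$. In the odd case it is spanned by the $F$-morphisms $X_\Sigma(U)\to E$ that kill a multiple of the Hodge class on each component, taken modulo torsion. We call these functions and morphisms \emph{integral vectors}. Any finitely many linear relations in $\pi_\Sigma$ hold exactly among integral vectors after multiplication by a suitable positive integer.

\subsection{Toric periods}\label{sec:periods}

When $\Sigma=\Sigma_K$ we write $G$ and $X$ for $G_\Sigma$ and $X_\Sigma$, so that $\dim X=j$. Embed the ad\`eles of $K$ in $\mathbb B_{\Sigma_K}$, by means of a global embedding if $j=0$. Each $b\in G$ defines a CM point $x(b)$ of $X(U)$. If $j=1$, this point is defined over $K^{\mathrm{ab}}$, and $x(tb)$ is its conjugate under the Artin symbol of $t\in\hat K^\times$. We write $\phi(b):=\phi(x(b))$.

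\begin{theorem}[Waldspurger, Yuan--Zhang--Zhang; {\cite[Theorems 1.2--1.4]{YZZ}}]\label{thm:GZ}
Let $\chi$ be a finite order character of $\Gamma$. If the period
\[ P_\chi(\phi):=\int_{K^\times\hat F^\times\backslash\hat K^\times}\chi(t)\phi(t)\,dt \]
is nonzero for some $\phi\in\pi_{\Sigma_K}$, then $\ord_{s=1}L(E/K,\chi,s)=j$.
\end{theorem}

By \textbf{(Add)}, the definition of $\Sigma_K$ and the theorem of Tunnell--Saito (\cite[Theorem 1.3]{YZZ}), there is a nonzero $\hat K^{\p,\times}$-invariant linear form
\begin{equation}\label{eq:toric}
\mathcal L:\pi^\p_{\Sigma_K}\longrightarrow\mathbb C.
\end{equation}

\subsection{The group $\Gamma$ as a lattice in $F_\p$}

For $x\in F_\p$ and $a\in F_\p^\times$, put
\[ u(x):=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad D_a:=\begin{pmatrix}a&0\\0&1\end{pmatrix},\qquad b_n:=D_{p^n}. \]
Choose $\theta\in K^\times$ with $\bar\theta=-\theta$, and choose the splitting at $\p$ so that $\theta=\left(\begin{smallmatrix}0&1\\ \theta^2&0\end{smallmatrix}\right)$. By class field theory, the map $x\mapsto\exp(x\theta)\in K_\p^\times$ identifies a small open subgroup of $F_\p$ with an open subgroup of $\Gamma$. We use it to regard $\Gamma$ as a $\Z_p$-lattice in $F_\p$. Uniformly for $x$ in a compact set,
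\begin{equation}\label{eq:limit}
b_n^{-1}\exp(p^nx\theta)\,b_n=\exp\begin{pmatrix}0&x\\p^{2n}\theta^2x&0\end{pmatrix}\longrightarrow u(x)\qquad(n\to\infty).
\end{equation}

\section{Integral cohomology and Whittaker functionals}

\subsection{Norms on cohomology}

Let $Y(U)/\Q$ be the Hilbert modular variety of level $U\subset\GL_2(\hat F)$. Let $\cX$ be $Y$ or one of the towers $X_\Sigma$, and let $i$ be its dimension. Using geometric \'etale cohomology, set
\[ H(\cX):=\varinjlim_U H^i(\cX(U),\Z_p)\otimes C. \]
Let $\|\cdot\|_U$ be the norm on $H(\cX)^U$ whose unit ball is the image of $H^i(\cX(U),\Z_p)\otimes\cO_C$.

The $\pi$-isotypic part of $H(\cX)$ is $\pi_\p\otimes\Xi$, where $\Xi=\pi^\p\otimes W\otimes C$. Here $\pi^\p$ is the prime-to-$\p$ factor of the relevant finite ad\`elic representation, and $W$ is a $\Q_p$-vector space. For a Shimura set $W=\Q_p$. For a Shimura curve $W=V:=H^1(E_{\bar F},\Q_p)$, and $\phi\otimes\eta$ is the class $\phi^*\eta$. For $Y$ we write $W=W_Y$. Its semisimplification is the tensor induction of $V$ to $G_\Q$ (\cite{BL}).

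Let $\psi:F_\p\to C^\times$ be the standard additive character. Fix a nonzero linear form $\lambda$ on $\pi_\p\otimes C$ with $\lambda(u(x)v)=\psi(x)\lambda(v)$. Let $\vol(U_\p)\in\Q^\times$ be the Haar measure of $\{x\in F_\p\mid u(x)\in U_\p\}$, where $\cO_{F_\p}$ has measure $1$.

\begin{definition}
An element $\xi\in\Xi^{U^\p}$ has \emph{property} (W) if there is $c>0$ such that
\[ \|v\otimes\xi\|_{U_\p U^\p}\ \ge\ c\,\left|\frac{\lambda(v)}{\vol(U_\p)}\right| \]
for every compact open subgroup $U_\p\subset\GL_2(F_\p)$ and every $v\in\pi_\p^{U_\p}$.
\end{definition}

Call a linear map $H(\cX)^{U^\p}\to H(\cX')^{U'^\p}$ \emph{bounded} if it commutes with $\GL_2(F_\p)$ and its operator norm on $U_\p$-invariants is bounded independently of $U_\p$. If a bounded map sends $v\otimes\xi$ to $v\otimes\xi'$ for all $v$, and $\xi'$ has (W), then $\xi$ has (W).

Pullback and trace between two prime-to-$\p$ levels are bounded, so (W) does not depend on $U^\p$. Prime-to-$\p$ translations and Galois automorphisms, extended $C$-linearly, are bounded too. This gives the first assertion below. The second follows because $\pi_\Sigma^\p$ and $V$ are absolutely irreducible.

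\begin{lemma}\label{lem:formal}
If a linear combination of prime-to-$\p$ translates of Galois conjugates of $\xi$ has \emph{(W)}, then so does $\xi$. For $\cX=X_\Sigma$, if one element of $\Xi$ has \emph{(W)}, then every nonzero element does.
\end{lemma}

\subsection{Hilbert modular varieties}

We recall the Hodge--Tate map from \cite[\S3.3]{Sch2}. A smooth rigid space $S$ of dimension $g$ over $C$ has a functorial map
\[ \HT:H^g(S,\Z_p)\otimes C\longrightarrow H^g(S,\hat\cO)\longrightarrow H^0(S,\Omega^g)(-g), \]
which is surjective if $S$ is a projective variety. We trivialize Tate twists when convenient.

If $S$ is the torus $\mathrm{Spa}\,C\langle T_1^{\pm1},\dots,T_g^{\pm1}\rangle$, then
\begin{equation}\label{eq:HTint}
\HT\bigl(H^g(S,\Z_p)\bigr)\subset\cO_C\langle T_1^{\pm1},\dots,T_g^{\pm1}\rangle\,\frac{dT_1}{T_1}\wedge\dots\wedge\frac{dT_g}{T_g}.
\end{equation}
Indeed, modulo torsion $H^g(S,\hat\cO^+)$ is almost equal to the free $\cO_C\langle T_i^{\pm1}\rangle$-module on the cup product of the Kummer classes of the $T_i$ (\cite[Lemmas 5.5 and 5.6]{Sch1}). The Kummer class of $T_i$ corresponds to $dT_i/T_i$ (\cite[Lemma 3.24]{Sch2}).

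The cuspidal cohomology of $Y(U)$ comes from a smooth projective toroidal compactification, whose holomorphic $g$-forms are the cusp forms of weight $2$. By functoriality, $\HT$ commutes with $\GL_2(\hat F)$. It therefore maps the $\pi$-isotypic part of $H(Y)$ onto the space of cusp forms in $\pi$. By multiplicity one, it has the form $\mathrm{id}\otimes h$ there, for a nonzero $G_{\Q_p}$-equivariant map $h:W_Y\to C(-g)$. Let $W_0$ be the largest $G_\Q$-stable subspace of $W_Y$ killed by $h$.

\begin{proposition}\label{prop:hilbert}
If $w\in W_Y\smallsetminus W_0$ and $0\neq v^\p\in\pi^\p$, then $v^\p\otimes w$ has \emph{(W)}.
\end{proposition}

\begin{proof}
For a level $U$, let $M_U$ be the trace dual of the lattice $\{x\in F\mid u(x)\in U\}$. The cusp at infinity of $Y(U)$ is described by the torus with characters $q^\alpha$, $\alpha\in M_U$. A basis of $\bigwedge^g_\Q F$ gives an invariant $g$-form $\omega_0$ on all these tori. A cusp form of level $U$ has an expansion $\sum_{\alpha\gg0}a_\alpha q^\alpha\,\omega_0$, with $a_\alpha=0$ for $\alpha\notin M_U$.

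The coefficient $a_1$ is a nonzero Whittaker functional on the cusp forms in $\pi$. By Lemma \ref{lem:formal} and the uniqueness of Whittaker functionals, we may replace $w$ by a Galois conjugate and $v^\p$ by another nonzero vector so that $\xi:=v^\p\otimes w$ satisfies
\[ a_1\bigl(\HT(v\otimes\xi)\bigr)=c_1\lambda(v)\qquad(v\in\pi_\p) \]
for some $c_1\neq0$. Fix $U^\p$ fixing $\xi$.

Let $\cD_U$ be the affinoid in the above torus on which $|q^\alpha|=|p|^{\mathrm{Tr}(\alpha)}$ for all $\alpha\in M_U$. The Tate abelian variety converges on $\cD_U$, because $|q^\alpha|<1$ there for $\alpha\gg0$, and it carries its canonical level $U$ structure (\cite[\S4]{Rap}, \cite[\S1.1]{Kat}). We obtain a morphism $\cD_U\to Y(U)_C^{\mathrm{an}}$ along which a cusp form pulls back to its $q$-expansion.

Choose a basis $\alpha_i$ of $M_U$ and put $T_i:=q^{\alpha_i}/p^{\mathrm{Tr}(\alpha_i)}$. These coordinates identify $\cD_U$ with the torus in \eqref{eq:HTint}. The covolume of $M_U$ is proportional to $\vol(U_\p)$, so
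\[ \frac{dT_1}{T_1}\wedge\dots\wedge\frac{dT_g}{T_g}=\pm c_2\vol(U_\p)\,\omega_0, \]
with $c_2\in\Q^\times$ independent of $U_\p$. Apply \eqref{eq:HTint} to the pullback of $v\otimes\xi$ and take the term with $\alpha=1$. We find
\[ |c_1\lambda(v)|\cdot|p|^g\le|c_2\vol(U_\p)|\cdot\|v\otimes\xi\|_U, \]
which is (W).
\end{proof}

\subsection{Transfer to Shimura sets and curves}\label{sec:transfer}

Put $r:=\lfloor g/2\rfloor$. Let $\ell\nmid 2p$ be a prime inert in $F$ at which $E$ has good reduction. Let $\alpha,\beta$ be the eigenvalues on $V$ of geometric Frobenius at $\ell\cO_F$.

\begin{theorem}[Tian--Xiao; {\cite[Theorem 1.6]{TX}}]\label{thm:TX}
For $U$ hyperspecial at $\ell$, the variety $Y(U)_{\bar\F_\ell}$ contains $\binom gr$ cycles of codimension $r$. Each is an iterated $\mathbb P^1$-bundle over the special fiber of a Shimura variety of dimension $g-2r$, attached to a quaternion algebra split at all finite places. The construction is compatible with changes of level and Hecke correspondences away from $\ell$.

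If $\alpha/\beta$ is not a root of unity, then the maps given by pullback to these cycles followed by Gysin pushforward have images whose sum contains the generalized eigenspace of $\Frob_\ell^{2g}$ on $W_Y\otimes\bar\Q_p$ for the eigenvalue $\alpha^{2r}\beta^{2(g-r)}$.
\end{theorem}

\begin{lemma}\label{lem:ell}
One can choose $\ell$ so that $\alpha/\beta$ is not a root of unity and $\alpha^{2r}\beta^{2(g-r)}$ is an eigenvalue of $\Frob_\ell^{2g}$ on $W_Y/W_0$.
\end{lemma}

\begin{proof}
Write $\mathrm{Ind}_F^\Q V=\bigoplus_\tau V_\tau$, and let $\mathbf H$ be the Zariski closure of the image of $G_\Q$ in this representation, over $\bar\Q_p$. It is reductive, and $\mathbf H^0$ surjects onto each $\GL(V_\tau)$ by \cite{Ser}. Hence its derived Lie algebra is a product of copies of $\mathfrak{sl}_2$, and each $V_\tau$ is the standard representation of one copy. Let $m_i$ be the number of $\tau$ belonging to the $i$-th copy.

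By \textbf{(Inert)}, some connected component of $\mathbf H$ permutes the $V_\tau$ cyclically. For $\sigma$ in this component, $\sigma^g$ has the same characteristic polynomial on all the $V_\tau$. Let $J(\sigma)$ be its invariant $\mathrm{tr}^2/\det$. The component contains an element $\sigma_0$ of finite order. A finite order automorphism of a nontrivial connected semisimple group centralizes a nontrivial torus, so $\sigma_0$ centralizes such a torus in the derived group of $\mathbf H^0$. For $t$ in this torus, $(\sigma_0t)^g=\sigma_0^gt^g$. Thus $J$ is not constant.

By Chebotarev's theorem there are infinitely many inert $\ell$ with $J(\Frob_\ell)\notin\{0,1,2,3,4\}$. Since $J(\Frob_\ell)=2+\alpha/\beta+\beta/\alpha$ is rational, $\alpha/\beta$ is not a root of unity for such $\ell$.

The semisimplification of $W_Y/W_0$ is a direct summand $W'$ of $\bigotimes_\tau V_\tau$. Because $h$ factors through $W_Y/W_0$, the Hodge--Tate component $C(-g)$ occurs in $W'\otimes C$. In $\bigotimes_\tau V_\tau\otimes C$ this component is a line spanned by a pure tensor. A nonzero pure tensor has nonzero projection to the constituent $\bigotimes_i\mathrm{Sym}^{m_i}$, which has multiplicity one. So $W'\otimes C$ contains this constituent.

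Take $e\geq1$ with $\Frob_\ell^{2ge}\in\mathbf H^0$. Its eigenvalues on $\bigotimes_i\mathrm{Sym}^{m_i}$ are all the numbers $(\alpha^{2a}\beta^{2(g-a)})^e$ with $0\le a\le g$, and these are distinct. Every eigenvalue of $\Frob_\ell^{2g}$ on $W'$ is one of the $\alpha^{2a}\beta^{2(g-a)}$, so each of them occurs.
\end{proof}

\begin{theorem}\label{thm:W}
For every admissible $\Sigma$, every nonzero $\xi\in\Xi$ for the tower $X_\Sigma$ has \emph{(W)}.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:formal} it suffices to find one $\xi$ with (W). We use induction on $\#\Sigma$.

Suppose that $\Sigma$ has no finite place, and take $\ell$ as in Lemma \ref{lem:ell}. By smooth and proper base change, each base variety in Theorem \ref{thm:TX} has the $\Z_p$-cohomology of $X_\Sigma(U)$. The special and generic fibers of $Y(U)$ have the same $\Z_p$-cohomology, by the toroidal compactification over $\Z_\ell$. Pullback and Gysin maps are defined over $\Z_p$, so they give bounded maps from $H(X_\Sigma)^{U^\p}$ to $H(Y)^{U^\p}$. By Theorem \ref{thm:TX} and Lemma \ref{lem:ell}, one of them carries some $\xi$ to a nonzero $v^\p\otimes w$ with $w\notin W_0$. Now apply Proposition \ref{prop:hilbert}.

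Next let $\fl\in\Sigma$ be finite and put $\Sigma':=\Sigma\smallsetminus\{\fl\}$. Take $U$ maximal at $\fl$. This is possible since $E$ is multiplicative at $\fl$. Let $U'\subset G_{\Sigma'}$ be Iwahori at $\fl$ and equal to $U$ elsewhere. One of $X_\Sigma(U)$ and $X_{\Sigma'}(U')$ is a curve and the other is a set. The curve has a semistable model at $\fl$, whose geometric dual graph $\Delta$ is bipartite and has the set as its set of edges. This description is equivariant away from $\fl$, and changes of level away from $\fl$ are \'etale on the models (\cite{Car}, \cite{Jar}, \cite{Var}; see \cite[\S1]{Nek2} for a summary).

If $X_\Sigma(U)$ is the set, we use the composite
\[ H^0(X_\Sigma(U),\Z_p)=C^1(\Delta,\Z_p)\longrightarrow H^1(\Delta,\Z_p)\lhook\joinrel\longrightarrow H^1(X_{\Sigma'}(U'),\Z_p). \]
Its kernel comes from functions on the vertices. The vertices form two copies of the set of geometric components of the curve, on which $\mathrm{SL}_2(F_\p)$ acts trivially. So the composite is injective on the $\pi$-part.

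If $X_\Sigma(U)$ is the curve, it is totally degenerate at $\fl$, and there is an exact sequence
\[ 0\longrightarrow H^1(\Delta,\Z_p)\longrightarrow H^1(X_\Sigma(U),\Z_p)\longrightarrow H_1(\Delta,\Z_p)(-1)\longrightarrow0. \]
The outer terms are equivariantly isomorphic after inverting $p$, so $\pi$ occurs in both. We compose with the inclusion $H_1(\Delta,\Z_p)\subset H^0(X_{\Sigma'}(U'),\Z_p)$.

In both cases we get a bounded map that is nonzero on the $\pi$-part. By strong multiplicity one it sends this part to the $\pi$-part of $H(X_{\Sigma'})$, where the induction hypothesis applies.
\end{proof}

\section{Traces of CM points}

\subsection{A test vector}

For $a\in F_\p^\times$ put $\lambda_a:=\lambda\circ D_a$, so that $\lambda_a(u(x)v)=\psi(ax)\lambda_a(v)$. Consider the compact open set
\[ A:=\bigl\{a\in F_\p^\times\mid\psi(a\Gamma)=1,\ \psi(ap^{-1}\Gamma)\ne1\bigr\}. \]
The Kirillov model of $\pi_\p\otimes C$ contains the characteristic function of $A$, which is fixed by some $U_\p$. On $\pi_\p^{U_\p}\otimes C$, the forms $\lambda_a$ with $a\in A$ are nonzero and finite in number. Hence some rational vector is killed by none of them. Let $v_\p$ be its average over $u(\Gamma)$ minus its average over $u(p^{-1}\Gamma)$. Then $\lambda_a(v_\p)$ takes finitely many values on $A$, all nonzero, and
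\begin{equation}\label{eq:test}
u(x)v_\p=v_\p\quad(x\in\Gamma),\qquad\sum_{x\in p^{-1}\Gamma/\Gamma}u(x)v_\p=0.
\end{equation}

Choose $v^\p\in\pi^\p_{\Sigma_K}$ with $\mathcal L(v^\p)\ne0$, where $\mathcal L$ is as in \eqref{eq:toric}. After scaling, $\phi:=v_\p\otimes v^\p$ is an integral vector that is invariant under $\hat F^\times$ and satisfies the relations \eqref{eq:test} exactly.

Let $T^\p\subset\hat K^{\p,\times}$ be a compact open subgroup fixing $\phi$, and put $\cG:=\hat K^\times/K^\times\hat F^\times T^\p$. The torsion subgroup $\cG_0$ of $\cG$ is finite, and $\cG/\cG_0=\Gamma$. Let $\cG_1$ be the intersection of $\cG_0$ with the image of $\hat K^{\p,\times}$, and lift its elements to $t_i\in\hat K^{\p,\times}$. The integral vector
\[ \phi_1:=\sum_it_i\phi=v_\p\otimes v_1^\p \]
is nonzero, since $\mathcal L(v_1^\p)=\#\cG_1\cdot\mathcal L(v^\p)$. Fix $U^\p$ fixing $\phi_1$.

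Let $R\subset\hat K^\times$ lift a set of representatives of $\cG_0/\cG_1$. Its elements are distinct modulo $K^\times\hat F^\times\hat K^{\p,\times}$. This separation of $\cG_1$ from $\cG_0$ follows \cite{CV2}. For $\gamma\in\Gamma$ with lift $t\in\hat K^\times$, define
\[ f_n(\gamma):=\sum_{\sigma\in\cG_0}\phi(\sigma tb_n)=\sum_{r\in R}\phi_1(rtb_n). \]
Fix $k\ge1$. By \eqref{eq:limit}, for all large $n$ we have
\begin{equation}\label{eq:shift}
f_n(\gamma+p^nx)=\sum_{r\in R}\bigl(u(x)\phi_1\bigr)(rtb_n)\qquad(x\in p^{-k}\Gamma).
\end{equation}
Thus, for large $n$, the function $f_n$ factors through $\Gamma_n$, and its sum over each coset of $\Gamma_n[p]$ is zero. Its values lie in $\Z$ if $j=0$, and in $E(K_n)$ if $j=1$.

Call a subgroup $Z\subset p^{-k}\Gamma/\Gamma$ a \emph{hyperplane} if it is the kernel of a character of order $p^k$, that is, of $x\mapsto\psi(ax)$ for some $a\in A$. For such $Z$, put
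\[ \phi_Z:=\sum_{x\in Z}u(x)\phi_1. \]
Let $\tilde Z\subset F_\p$ be the preimage of $Z$. The stabilizer of $\phi_Z$ in $\GL_2(F_\p)$ is open and contains $u(\tilde Z)$. Intersecting it with a maximal compact subgroup containing $u(\tilde Z)$, we obtain a level $U_Z=U_{Z,\p}U^\p$ with $u(\tilde Z)\subset U_{Z,\p}$ such that $\phi_Z$ is defined on $X(U_Z)$. Let $\|\phi_Z\|$ mean $\|\phi_Z\|_{U_Z}$ if $j=0$, and $\|\phi_Z^*\eta\|_{U_Z}$ if $j=1$. Here $\eta$ is a fixed nonzero element of $H^1(E_{\bar F},\Z_p)$.

\begin{lemma}\label{lem:lower}
There is $c>0$ such that $\|\phi_Z\|\ge c$ for all $k$ and all hyperplanes $Z$.
\end{lemma}

\begin{proof}
Let $a\in A$ define $Z$. Translation by $D_a$ is an isometry from level $U_Z$ to level $D_aU_ZD_a^{-1}$. The latter contains $u(a\tilde Z)$, so $\vol(D_aU_{Z,\p}D_a^{-1})$ is an integer multiple of $\#Z\cdot\mu_a$, where $\mu_a$ is the measure of $a\Gamma$. On the other hand,
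\[ \lambda\Bigl(D_a\sum_{x\in Z}u(x)v_\p\Bigr)=\#Z\cdot\lambda_a(v_\p). \]
The two factors $\#Z$ cancel in (W). By Theorem \ref{thm:W}, $\|\phi_Z\|$ is at least a fixed positive constant times $|\lambda_a(v_\p)/\mu_a|$. This quantity takes finitely many values on $A$, all positive.
\end{proof}

\subsection{Equidistribution and supersingular points}

Let $U$ be a level. If $j=0$, put $\mathcal S:=X(U)$ and let $\red$ be the identity. If $j=1$, let $\q\notin\Sigma_K\cup\{\p\}$ be a prime inert in $K$ at which $U$ is maximal. Let $\mathcal S$ be the set of supersingular points of $X(U)$ modulo $\q$, and let $\red$ be reduction at a fixed place above $\q$.

In both cases the reduced norm gives a map $\nu:\mathcal S\to F_+^\times\backslash\hat F^\times/\nrd(U)$. Call two points \emph{linked} if they have the same image under $\nu$. When $j=1$, this means that they lie on the same geometric component.

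\begin{theorem}[Cornut--Vatsal; {\cite[Corollary 2.10 and \S3]{CV1}}]\label{thm:CV}
Fix $U$, and also $\q$ if $j=1$. Let $R\subset\hat K^\times$ be a finite set whose elements are distinct modulo $K^\times\hat F^\times\hat K^{\p,\times}$. The following holds for all large $n$. Given $t_0\in\hat K^\times$ and points $s_r\in\mathcal S$ linked to $\red x(rt_0b_n)$, there is $t\in\hat K^\times$ such that $\red x(rtb_n)=s_r$ for every $r\in R$.
\end{theorem}

For $j=1$ we also need a weak form of Ihara's lemma, which plays the same part in \cite{Cor} and \cite{Vat2}. We prove it directly, so as to allow every $p$ and every level. The use of the special fiber is modeled on Mazur's principle (cf.\ \cite{Jar}). Let $\F$ be the residue field of $\q$ and $\F'$ its quadratic extension.

\begin{lemma}\label{lem:ihara}
Suppose that $j=1$. There is an integer $m_1$ such that, for each $m$, infinitely many primes $\q$ inert in $K$ have the following property. Let $U=U_\p U^\p$, and let $\varphi:X(U)\to E$ be an $F$-morphism invariant under $\hat F^\times$. If
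\[ \varphi(s)-\varphi(s')\in p^mE(\F')\qquad\text{for all linked }s,s'\in\mathcal S, \]
then $p^{m_1}\varphi^*$ is zero on $H^1(E_{\bar F},\Z/p^m)$.
\end{lemma}

\begin{proof}
Fix a complex conjugation in $G_F$, and nonzero eigenvectors $\eta^\pm\in H^1(E_{\bar F},\Z_p)$ for it with eigenvalues $\pm1$. As $V$ is irreducible, there is $m_2$ such that both $\Z_p[G_F]\eta^+$ and $\Z_p[G_F]\eta^-$ contain $p^{m_2}H^1(E_{\bar F},\Z_p)$. Take $\q$ whose Frobenius on $K(E[p^m])$ is this complex conjugation. We exclude the primes above $p$, the bad primes of $E$ and the primes where $U^\p$ is not maximal. Write $\Fr$ for the Frobenius endomorphism over $\F$.

Modulo $p^m$, the class $\eta^+$ is a homomorphism $T_pE\to\Z/p^m$ that kills $(1-\Fr)T_pE$. It is therefore the pushout of the Lang torsor $1-\Fr:E_\F\to E_\F$ along a homomorphism $E(\F)\to\Z/p^m$.

Let $X_0$ be the curve obtained by adding Iwahori level at $\q$, with degeneracy maps $\delta_1,\delta_2$ to $X(U)$. Put
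\[ \Phi:=\varphi\delta_1-\varphi\delta_2:X_0\longrightarrow E. \]
The map $\varphi$ extends to the smooth model of $X(U)$ by the N\'eron property, so $\Phi$ extends to the semistable model of $X_0$.

The special fiber of $X_0$ consists of two copies of $X(U)_\F$ (\cite{Car}, \cite{Jar}). Up to the action of $\hat F^\times$, the pair $(\delta_1,\delta_2)$ is $(1,\Fr)$ on the first copy and $(\Fr,1)$ on the second, and $s\in\mathcal S$ on the first is glued to $\Fr(s)$ on the second. In particular $\varphi(s)\in E(\F')$.

So $\Phi$ equals $(1-\Fr)\varphi$ on the first copy and $(1-\Fr)(-\varphi)$ on the second. The pullback of the Lang torsor is thereby trivialized on each copy. At the node $s$ the two trivializations differ by
\[ \varphi(s)+\Fr\,\varphi(s)=\mathrm{Tr}_{\F'/\F}\,\varphi(s). \]
By hypothesis, this is constant modulo $p^mE(\F)$ on each geometric connected component. Hence $\Phi^*\eta^+=0$ in $H^1(X_{0,\bar\F},\Z/p^m)$.

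This group injects into $H^1(X_{0,\bar F},\Z/p^m)$. As $\Phi$ is defined over $F$, the kernel of $\Phi^*$ is $G_F$-stable, and so contains $p^{m_2}\eta^-$. Restricting to the first copy gives, modulo $p^m$,
\[ 0=p^{m_2}\varphi^*(1-\Fr)^*\eta^-=2p^{m_2}\varphi^*\eta^-. \]
The kernel of $\varphi^*$ is $G_F$-stable as well, so $2p^{2m_2}\varphi^*=0$. We may take $m_1=2m_2+1$.
\end{proof}

\subsection{Bounded divisibility}

Put $M_n:=\Z$ if $j=0$, and $M_n:=E(K_n)/E(K_n)_{\mathrm{tors}}$ if $j=1$.

\begin{proposition}\label{prop:indiv}
There is an integer $m$, independent of $k$, with the following property. For each $k\geq1$, all sufficiently large $n$ and every hyperplane $Z\subset p^{-k}\Gamma/\Gamma$, there is $\gamma\in\Gamma_n$ such that
\[ \sum_{x\in Z}f_n(\gamma+p^nx)\notin p^mM_n. \]
\end{proposition}

\begin{proof}
There are finitely many hyperplanes for each $k$. Suppose then that, for some $m$, $k$ and $Z$, and for infinitely many $n$, all these sums lie in $p^mM_n$. We must bound $m$ independently of $k$ and $Z$. By \eqref{eq:shift}, the sums are
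\begin{equation}\label{eq:sums}
\sum_{r\in R}\phi_Z(rtb_n)\qquad(t\in\hat K^\times).
\end{equation}
We shall apply Theorem \ref{thm:CV} at level $U_Z$ to two tuples $(s_r)$ that differ in only one coordinate, and subtract the resulting sums. As $t_0$ varies, the value of $\nu$ in that coordinate runs through a coset of the image of $N_{K/F}\hat K^\times$. Let $\omega$ be the quadratic character of $\hat F^\times$ attached to $K$. Its kernel is $F_+^\times N_{K/F}\hat K^\times$.

\emph{The case $j=0$.} Put $G^+:=\ker(\omega\circ\nrd)\subset G$ and $G^{\p,+}:=G^\p\cap G^+$. For a suitable $n$ we obtain
\begin{equation}\label{eq:const}
\phi_Z(by)\equiv\phi_Z(b)\pmod{p^m}\qquad(b\in G^+b_n,\ y\in G^\p,\ \nrd y=1).
\end{equation}
Since $E$ has no complex multiplication, $\pi_{\Sigma_K}^\p$ is not isomorphic to its twist by $\omega$. It therefore stays irreducible under $G^{\p,+}$. The vectors $y'(y-1)v_1^\p$, with $y'\in G^{\p,+}$ and $y$ as in \eqref{eq:const}, span a nonzero $G^{\p,+}$-stable subspace, hence the whole space.

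Fix $y_0\in G^\p\smallsetminus G^+$. There is an integer $N_0\ne0$, independent of $k$ and $Z$, such that $N_0v_1^\p$ and $N_0y_0v_1^\p$ are $\Z$-linear combinations of these vectors. By \eqref{eq:const}, both $N_0\phi_Z(b)$ and $N_0\phi_Z(by_0)$ are divisible by $p^m$ for $b\in G^+b_n$. Hence $\|\phi_Z\|\le|p^m/N_0|$, and Lemma \ref{lem:lower} bounds $m$.

\emph{The case $j=1$.} The group $E(K_\infty)[p^\infty]$ is finite by \cite{Ser}. Let $p^{m_0}$ kill it, and put $\varphi:=p^{m_0}\phi_Z$. Then $p^{m_0}$ times each sum \eqref{eq:sums} lies in $p^mE(K_n)$.

Choose $\q$ by Lemma \ref{lem:ihara}. Since $\q$ is inert in $K$, the prime $\q\cO_K$ splits completely in $K_\infty$, with residue field $\F'$. Reducing the sums, we find that $\varphi(s)-\varphi(s')\in p^mE(\F')$ for all linked $s,s'$ above one coset of the norms. The map $\Fr$ commutes with $\varphi$. It translates $\nu$ by a uniformizer at $\q$ or its inverse, on which $\omega=-1$. So the same relation holds for all linked pairs.

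Lemma \ref{lem:ihara} now gives $\|\phi_Z\|\le|p|^{m-m_0-m_1}$, and Lemma \ref{lem:lower} again bounds $m$.
\end{proof}

\section{On the density of vanishing twists}

\subsection{Zeros on a grid}

For a nonzero polynomial $\Theta=\sum_Ic_IT^I\in C[T_1,\dots,T_d]$ and $\rho\ge0$, put
\[ \ord_\rho\Theta:=\min_I\bigl(\ord_pc_I+\rho\deg T^I\bigr). \]
This is a piecewise linear function of $\rho$. The next lemma is an analytic variant of the Schwartz--Zippel bound.

\begin{lemma}\label{lem:grid}
Let $S_1,\dots,S_d\subset C$ be sets of $N$ elements, all of valuation at least $\rho'$. If $\Theta$ vanishes on a proportion $\delta$ of $S_1\times\dots\times S_d$, then the slopes of $\rho\mapsto\ord_\rho\Theta$ on $(0,\rho')$ are at least $\delta N$.
\end{lemma}

\begin{proof}
Let $\rho\in(0,\rho')$ be a rational number at which the function is smooth, with slope $\mu$. Rescale the variables by an element of valuation $\rho$, and rescale $\Theta$. We may then assume that the $S_i$ lie in the maximal ideal of $\cO_C$, and that $\Theta$ is integral with reduction $\bar\Theta\ne0$ homogeneous of degree $\mu$.

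The quotient of $\cO_C[T_1,\dots,T_d]$ by the polynomials $\prod_{s\in S_i}(T_i-s)$ is free of rank $N^d$. Multiplication by $\Theta$ on it has rank $(1-\delta)N^d$. This is at least the rank of multiplication by $\bar\Theta$ on $\bar\F_p[T_1,\dots,T_d]/(T_1^N,\dots,T_d^N)$.

Let $T^I$ be the lexicographically leading monomial of $\bar\Theta$. The products $T^J\bar\Theta$ for which $T^{I+J}$ is nonzero in this quotient have distinct leading monomials, so they are linearly independent. There are at least $N^d-\mu N^{d-1}$ of them. Hence $\mu\ge\delta N$.
\end{proof}

\subsection{A Jensen inequality}

For a function $f$ on $\Gamma_n$, write $\hat f(\chi):=\sum_\gamma\chi(\gamma)f(\gamma)$.

\begin{proposition}\label{prop:jensen}
Let $1\le k<n$, let $M$ be a free $\Z$-module of finite rank and let $f:\Gamma_n\to M$. Suppose that
\begin{itemize}
\item[(a)] the sum of $f$ over every coset of $\Gamma_n[p]$ is zero;
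\item[(b)] for every character $\chi$ of order $p^n$, the sum of $f$ over some coset of $Z_\chi:=\Gamma_n[p^k]\cap\ker\chi$ does not lie in $p^mM$.
\end{itemize}
Then $\hat f$ vanishes on a proportion at most $(m+2d+1)/k$ of the characters of order $p^n$.
\end{proposition}

\begin{proof}
Identify $\Gamma_n$ with $(\Z/p^n)^d$ and its characters with $\mu_{p^n}^d$. For $\chi$ of order $p^n$ and $1\le i\le k$, let $\delta_i(\chi)$ be the proportion of zeros of $\hat f$ in the coset $\chi\cdot\mu_{p^{n-i}}^d$. For each $i$, these cosets partition the characters of order $p^n$. Averaging over $\chi$, we see that it is enough to prove
\begin{equation}\label{eq:goal}
\sum_{i=1}^k\delta_i(\chi)\le m+2d+1.
\end{equation}

Fix $\chi$. Replace $f$ by one of its coordinates for which (b) still holds for this $\chi$. This can only increase the $\delta_i(\chi)$, so we may assume that $M=\Z$. Put
\[ \Theta:=\sum_{\gamma\in[0,p^n)^d}\chi(\gamma)f(\gamma)(1+T)^\gamma\in\cO_C[T_1,\dots,T_d]. \]
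Its value at $T=\zeta-1$, for $\zeta\in\mu_{p^n}^d$, is $\hat f(\chi\zeta)$.

For $0\le i\le k$, let $\rho_i:=1/\bigl((p-1)p^{n-i-1}\bigr)$. This is the least valuation of $\zeta-1$ for $\zeta\in\mu_{p^{n-i}}$, and $\rho_i-\rho_{i-1}=p^{-(n-i)}$. Lemma \ref{lem:grid}, with $N=p^{n-i}$, gives $\ord_{\rho_i}\Theta-\ord_{\rho_{i-1}}\Theta\ge\delta_i(\chi)$. Since $\ord_{\rho_0}\Theta\ge0$, we get
\begin{equation}\label{eq:lowerJ}
\sum_{i=1}^k\delta_i(\chi)\le\ord_{\rho_k}\Theta.
\end{equation}

Now put $N:=p^{n-k}$, and let $\Theta_0$ be the remainder of $\Theta$ on division by the polynomials $(1+T_i)^N-1$. These are monic, and their roots have valuation at least $\rho_k$. So $\ord_{\rho_k}\Theta_0\ge\ord_{\rho_k}\Theta$. As $\Theta_0$ has degree less than $N$ in each variable and $N\rho_k\le2$, it follows that
\begin{equation}\label{eq:upperJ}
\ord_{\rho_k}\Theta\le\ord_0\Theta_0+2d.
\end{equation}
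The coefficients of $\Theta_0$ in the integral basis $(1+T)^\gamma$, $\gamma\in[0,N)^d$, are the sums
\[ \sum_{z\in\Gamma_n[p^k]}\chi(\gamma+z)f(\gamma+z). \]

Choose $\gamma\in\Gamma_n$ such that the sum of $f$ over $\gamma+Z_\chi$ is not divisible by $p^m$. The group $Q:=\Gamma_n[p^k]/Z_\chi$ is cyclic of order $p^k$. Put
\[ y:=\sum_{z\in\Gamma_n[p^k]}f(\gamma+z)[z]\in\Z[Q], \]
so that $y\notin p^m\Z[Q]$. Let $\mathcal N\in\Z[Q]$ be the sum of the elements of $Q[p]$. It generates the kernel of $\chi:\Z[Q]\to\Z[\mu_{p^k}]$, and $\mathcal Ny=0$ by (a).

If $\ord_p\chi(y)\geq m+1$, then $y\in p^{m+1}\Z[Q]+\mathcal N\Z[Q]$. Multiplying by $p-\mathcal N$, which kills $\mathcal N$, we would get $py\in p^{m+1}\Z[Q]$, a contradiction. Thus $\ord_0\Theta_0\le m+1$. Together with \eqref{eq:lowerJ} and \eqref{eq:upperJ}, this proves \eqref{eq:goal}.
\end{proof}

\subsection{Non-vanishing of periods}

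We can now prove Theorem \ref{thm:A}.

\begin{theorem}\label{thm:main}
For all but $o(p^{nd})$ characters $\chi$ of $\Gamma_n$, the period $P_\chi$ is nonzero on $\pi_{\Sigma_K}$, and hence $\ord_{s=1}L(E/K,\chi,s)=j$.
\end{theorem}

\begin{proof}
Let $m$ be as in Proposition \ref{prop:indiv}, and fix $k$. Multiplication by $p^n$ identifies $p^{-k}\Gamma/\Gamma$ with $\Gamma_n[p^k]$, and the groups $Z_\chi$ correspond to hyperplanes. So $f_n:\Gamma_n\to M_n$ satisfies the hypotheses of Proposition \ref{prop:jensen} for all large $n$. By construction, $\hat f_n(\chi)$ is a nonzero multiple of $P_\chi(b_n\phi)$.

Among the characters of order exactly $p^n$, the proportion with $P_\chi=0$ is therefore at most $(m+2d+1)/k$ for large $n$. Since $m$ does not depend on $k$, this proportion tends to $0$. Summing over the orders $p^{n'}$ with $n'\le n$ gives the first assertion, and Theorem \ref{thm:GZ} gives the second.
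\end{proof}

\section{An application: growth of Mordell--Weil ranks}\label{sec:rank}

For a character $\chi$ of $\Gamma_n$, let $r_\chi$ be its multiplicity in $E(K_n)\otimes\bar\Q$. We use the following extension of the theorems of Kolyvagin and Bertolini--Darmon. It applies because $E$ has no complex multiplication.

\begin{theorem}[Nekov\'a\v r]\label{thm:nek}
\begin{itemize}
\item[(a)] If $L(E/K,\chi,1)\ne0$, then $r_\chi=0$ \emph{(\cite{Nek2})}.
\item[(b)] If $j=1$ and $P_\chi\ne0$, then $r_\chi=1$ \emph{(\cite[Theorem 3.2]{Nek1})}.
\end{itemize}
\end{theorem}

The remaining characters are handled by a uniform bound.

\begin{lemma}\label{lem:bound}
The integers $r_\chi$ are bounded independently of $n$ and $\chi$.
\end{lemma}

\begin{proof}
Let $S$ be the set of places of $K$ above $p$, infinity and the bad primes of $E$. Kummer theory and inflation-restriction show that $r_\chi$ is at most the rank of $H^1(G_{K,S},T_pE\otimes\chi^{-1})$ over $\Z_p[\chi]$. The character $\chi$ is trivial modulo the maximal ideal of this ring. Hence the rank is at most $\dim_{\F_p}H^1(G_{K,S},E[p])$.
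\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The rank of $E(K_n)$ is the sum of the $r_\chi$ over the $p^{nd}$ characters of $\Gamma_n$. By Theorems \ref{thm:main} and \ref{thm:nek}, all but $o(p^{nd})$ of the terms equal $j$. By Lemma \ref{lem:bound}, the others contribute $o(p^{nd})$.
\end{proof}

\end{document}
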